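\documentclass[reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem*{claim*}{Claim}
\setlist[enumerate]{label={\upshape(\roman*)},leftmargin=2pc}

\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\otp}{otp}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\OD}{\mathrm{OD}}
\newcommand{\VL}{V_{\lambda+1}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\rest}{{\restriction}}
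\newcommand{\Set}[2]{\{#1\mid #2\}}
\newcommand{\seq}[2]{\langle #1\mid #2\rangle}

\title{Scales and uniformization from I0-embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue for $L(\VL)$ of the Martin--Steel theorem on scales in $L(\mathbb{R})$. If there is an I0-embedding at $\lambda$, then, in $L(\VL)$, every $\mathbf{\Sigma}^2_1$-subset of $\VL$ is the projection of a tree on ordinals, and the class $\mathbf{\Sigma}^2_1$ has the scale and uniformization properties. In particular, $L(\VL)$ contains a uniformization of every relation that is $\Sigma^1_n$-definable over $V_\lambda$ with parameters in $\VL$. These conclusions fail for $\Pi^2_1$, and the sets that are Suslin and co-Suslin in $L(\VL)$ are exactly the $\mathbf{\Delta}^2_1$-sets. We also obtain an analogue of Solovay's Basis Theorem and a single tree whose presence makes an inner model $\Sigma^1_n$-correct at $\lambda$ for all $n$.
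\end{abstract}

\maketitle

\section{Introduction}

The theory of definable sets of reals under determinacy has two sides. One consists of regularity properties, such as the Perfect Set Property and the Baire Property. The other is structural: definable sets are represented as projections of trees on ordinals, and these representations yield scales, uniformizations, basis theorems and correct inner models. The first side has been transferred with much success to singular cardinals of countable cofinality. In this paper, we transfer a central theorem of the second.

An \emph{I0-embedding} is an elementary embedding $j:L(\VL)\to L(\VL)$ with critical point below $\lambda$. The cardinal $\lambda$ is then the supremum of the critical sequence $\vec\lambda=\seq{\lambda_n}{n<\omega}$, where $\lambda_0=\crit(j)$ and $\lambda_{n+1}=j(\lambda_n)$. Woodin discovered that such an embedding makes $L(\VL)$ behave in many ways like $L(\mathbb{R})$ under the Axiom of Determinacy (see \cite{Woo11} and \cite{Dim18}). For example, $\lambda^+$ is measurable in this model, and Cramer \cite{Cra15} showed that all of its subsets of $\VL$ have the Perfect Set Property. Dimonte, Iannella and L\"ucke \cite{DIL23} obtained perfect set and Baire category theorems from I2- and I0-embeddings, and the strength of such statements is studied further in \cite{BDM25} and \cite{DPT24}. On the structural side, the classical model is the following result:

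\begin{thm}[Martin--Steel, \cite{MS83}]\label{thm:MS}
If the Axiom of Determinacy holds in $L(\mathbb{R})$, then the class $\Sigma^2_1$ has the scale property in $L(\mathbb{R})$. In particular, in this model, every $\mathbf{\Sigma}^2_1$-set is Suslin and every $\mathbf{\Sigma}^2_1$-relation has a uniformization.
\end{thm}

The proof of this theorem compares reals by means of infinite games. That method is not available at $\lambda$, where determinacy already fails for $\lambda$-Borel sets (see \cite{DMR25}). Two kinds of tree representations have been used instead. One is Woodin's $\mathbb{U}(j)$-representability (see \cite{Woo11} and \cite{Cra15}). The other is given by Laver's higher Shoenfield trees for $\Sigma^1_2$-sets \cite{Lav97}, which are the main tool in \cite[Section 3]{DIL23}. Neither is built on a set that can in general be well-ordered in $L(\VL)$. A node of a higher Shoenfield tree, for instance, contains a function from an element of $V_\lambda$ to $\lambda^+$. Therefore, these trees do not come with leftmost branches. Uniformization theorems for certain $\lambda$-Borel relations are proven in \cite{DMR25}, but we know of no earlier result that uniformizes all second-order definable relations inside $L(\VL)$.

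To state our results, fix an I0-embedding with critical sequence $\vec\lambda$. Given $r\in\VL$, a set $A\subseteq\VL^m$ is $\Sigma^2_1(r)$ if there is a $\Sigma_1$-formula $\varphi$ with
\[
A=\Set{\vec x\in\VL^m}{L(\VL)\models\varphi(\vec x,r,\VL)}.
\]
We write $\Sigma^2_1$ for $\Sigma^2_1(\emptyset)$ and $\mathbf{\Sigma}^2_1$ for the union of the classes $\Sigma^2_1(r)$. The classes $\Pi^2_1$ and $\mathbf{\Delta}^2_1$ are derived from these as usual. Every set that is $\Sigma^1_n$-definable over $V_\lambda$ with parameters in $\VL$ is $\mathbf{\Delta}^2_1$.

For $x\in\VL$, set $\hat x=\seq{x\cap V_{\lambda_n}}{n<\omega}$. A \emph{representation} is a tree\footnote{A tree on a finite product consists of tuples of finite sequences of equal length and is closed under initial segments. We write $p[S]$ for the projection of the set of infinite branches of $S$ along the last coordinate.} $S$ on $V_\lambda^m\times\eta$, for some ordinal $\eta$, such that the first $m$ coordinates of every node are initial segments of sequences of the form $\hat x$. It represents the set
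\[
A_S=\Set{\langle x_0,\ldots,x_{m-1}\rangle\in\VL^m}{\langle\hat x_0,\ldots,\hat x_{m-1}\rangle\in p[S]}.
\]
We call a set \emph{Suslin} if it has a representation \emph{that is an element of $L(\VL)$}. Our main result is proven in Section \ref{section:Suslin}:

\begin{thm}\label{thm:Suslin}
If there is an I0-embedding $j:L(\VL)\to L(\VL)$, then every $\mathbf{\Sigma}^2_1$-set is Suslin.
\end{thm}

A sequence $\seq{x_i}{i<\omega}$ \emph{converges} to $x$ in $\VL$ if, for each $n$, we have $\hat x_i(n)=\hat x(n)$ for all large $i$. A \emph{scale} on $A\subseteq\VL$ is a sequence of maps $\varphi_n:A\to\Ord$ with the following property: if elements $x_i$ of $A$ converge to $x$ and each sequence $\seq{\varphi_n(x_i)}{i<\omega}$ has an eventual value $\alpha_n$, then $x\in A$ and $\varphi_n(x)\leq\alpha_n$ for all $n$. Set $\varphi_n(y)=\infty$ for $y\notin A$. The scale is a \emph{$\Gamma$-scale} if the relations ``$x\in A$ and $\varphi_n(x)\leq\varphi_n(y)$'' and ``$x\in A$ and $\varphi_n(x)<\varphi_n(y)$'' in the variables $n$, $x$ and $y$ belong to $\Gamma$. In Section \ref{section:Scales}, we derive the counterpart of Theorem \ref{thm:MS}:

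\begin{thm}\label{thm:Scales}
If there is an I0-embedding $j:L(\VL)\to L(\VL)$, then there is $w\in\VL$ such that the following statements hold whenever $r\in\VL$ codes a pair with first component $w$:
\begin{enumerate}
\item Every $\Sigma^2_1(r)$-subset of $\VL$ has a $\Sigma^2_1(r)$-scale.
\item Every $\Sigma^2_1(r)$-subset of $\VL^2$ is uniformized by a function with a $\Sigma^2_1(r)$-graph.
\end{enumerate}
In particular, the class $\mathbf{\Sigma}^2_1$ has the scale and uniformization properties.
\end{thm}

Some parameter $w$ is needed here. Since $j$ moves every cofinal $\omega$-sequence in $\lambda$, no such sequence is definable in $L(\VL)$ from $\lambda$ alone. The next result, proven in Section \ref{section:Negative}, shows that uniformization breaks down at the same level as in $L(\mathbb{R})$:

\begin{thm}\label{thm:Negative}
If there is an I0-embedding $j:L(\VL)\to L(\VL)$, then the following statements hold:
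\begin{enumerate}
\item There is a $\Pi^2_1$-relation that is not Suslin and has no uniformization in $L(\VL)$.
\item If a subset of $\VL$ and its complement are both Suslin, then they are $\mathbf{\Delta}^2_1$.
\end{enumerate}
\end{thm}

Together, these results identify the Suslin and co-Suslin sets, and show that they form a basis for true $\mathbf{\Sigma}^2_1$-statements, as in Solovay's Basis Theorem for $L(\mathbb{R})$:

\begin{cor}\label{cor:Basis}
If there is an I0-embedding $j:L(\VL)\to L(\VL)$, then the following statements hold:
\begin{enumerate}
\item A subset of $\VL$ is Suslin and co-Suslin if and only if it is $\mathbf{\Delta}^2_1$.
\item If $x\in\VL$, $\psi$ is a first-order formula and some $B\subseteq\VL$ in $L(\VL)$ satisfies $\langle\VL,\in,B\rangle\models\psi(x)$, then some Suslin and co-Suslin set has this property.
\end{enumerate}
\end{cor}

The consequences of I2 obtained in \cite{DIL23} rest on Laver's proof that certain inner models are $\Sigma^1_2$-correct at $\lambda$. Our representations give correctness at all finite levels:

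\begin{cor}\label{cor:Correct}
If $j:L(\VL)\to L(\VL)$ is an I0-embedding with critical sequence $\vec\lambda$, then there is a representation $S\in L(\VL)$ such that $\VL\cap M\prec\VL$ holds for every inner model $M$ of $\mathrm{ZFC}$ with $V_\lambda\cup\{\vec\lambda,S\}\subseteq M$.
\end{cor}

The proof of Theorem \ref{thm:Suslin} has three steps. First, we show in Section \ref{section:Trees} that a tree on $B\times Z$ with $B\in V_\lambda$ can be mapped, inside $L(\VL)$, into a tree on $B\times\Ord$ with the same projection. Second, given a $\Sigma^2_1$-set $A$, we use the inverse limits of Laver and Cramer to build a tree of this form whose branches reflect pairs $\langle x,z\rangle$ with $x\in A$ and $z\notin A$ to a cardinal below $\lambda_0$. Its projection is a well-founded relation. Third, we apply the first step to this tree and move the result along the iteration of $j$. This produces a well-founded Suslin relation on $\VL$ in which every element of $A$ lies below every element of its complement. The set $A$ is then a section of this relation. None of our proofs uses $\mathbb{U}(j)$-representations or generic absoluteness.

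\section{Negative results}\label{section:Negative}

We work in $\mathrm{ZFC}$. For the rest of the paper, fix an I0-embedding $j$ with critical sequence $\vec\lambda$ and a well-ordering $\lhd$ of $V_\lambda$. Set $N=L(\VL)$ and $N_\alpha=L_\alpha(\VL)$, and let $\Theta$ be the supremum of the ordinals that are surjective images of $\VL$ in $N$. We write $\OD_r$ for the class of sets that are definable \emph{in $N$} from $r$ and ordinals.

Any sequence of at most $\lambda$ elements of $\VL$ can be coded by one element. For finite tuples, we use the code $\bigcup_{i<m}\{i\}\times x_i$. This coding commutes with intersections with $V_{\lambda_n}$, and hence a relation is Suslin if and only if the set of its codes is Suslin. We will use the following standard facts:

\begin{lem}\label{lem:Basic}
\begin{enumerate}
\item Every element of $N$ is in $\OD_r$ for some $r\in\VL$. There is a map $\langle\xi,r\rangle\mapsto D^r_\xi$ on $\Ord\times\VL$ that is $\Sigma_1$-definable in $N$ from $\VL$ and satisfies $\OD_r=\Set{D^r_\xi}{\xi\in\Ord}$.
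\item A non-empty set in $N$ belongs to $N_\Theta$ if and only if its transitive closure is a surjective image of $\VL$ in $N$. Moreover, $N_\Theta\prec_{\Sigma_1}N$.
\item There is a sequence of surjections $\seq{\pi_\alpha:\VL\to N_\alpha}{\alpha<\Theta}$ that is definable in $N$ from $\lambda$. Every function in $N$ from an element of $N_\Theta$ to $\Theta$ is bounded.
\item If $a\in N_\Theta$, then the set of all functions in $V$ from subsets of $V_\lambda$ to $a$ is an element of $N_\Theta$.
\item Every subset of $\VL$ that is well-orderable in $N$ has cardinality at most $\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Statements (i) and (ii) are proven as for $L(\mathbb{R})$ (see \cite{Dim18} and \cite{Woo11}). In (i), the ordinal $\xi$ codes a formula, a level $\alpha$ and finitely many ordinal parameters, and $D^r_\xi$ is the subset of $N_\alpha$ that they define with the help of $r$.

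For (iii), let $\pi_\alpha$ send the code of $\langle r,y\rangle$ to $f(y)$, where $f$ is the least surjection from $\VL$ onto $N_\alpha$ in $\OD_r$. If there is no such $f$, or the argument is not a code, use the value $\emptyset$. An unbounded function $g:\VL\to\Theta$ in $N$ would give the surjection $\langle x,y\rangle\mapsto\pi_{g(x)}(y)$ onto $N_\Theta$, which is impossible. For (iv), choose $\pi_\alpha$-preimages of the values of a given function and code them by one element of $\VL$. Finally, (v) follows from Woodin's theorem that $\lambda^+$ is measurable in $N$ (see \cite{Woo11}), because this excludes injective $\lambda^+$-sequences of subsets of $V_\lambda$ in $N$.
\end{proof}

Call $r\in\VL$ \emph{adequate} if $\lhd$ and $\vec\lambda$ are definable over $\langle V_\lambda,\in,r\rangle$. Every element of $N$ is in $\OD_r$ for some adequate $r$.

\begin{prop}\label{prop:Leftmost}
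Let $r$ be adequate. The sets with representations in $\OD_r$ are closed under finite intersections and under sections at points in $\OD_r$. Every non-empty set of this kind has an element in $\OD_r$.
\end{prop}

\begin{proof}
For intersections, pair the ordinal coordinates of the trees. For sections, fix the corresponding coordinate. For the last statement, use $\lhd$ to well-order $V_\lambda^m\times\eta$ and take the leftmost branch.
\end{proof}

The first part of the next proof is the classical argument of Kechris and Solovay (see \cite{MS83}).

\begin{proof}[Proof of Theorem \ref{thm:Negative}]
(i) Set $R=\Set{\langle x,y\rangle\in\VL^2}{y\notin\OD_x}$. This relation is $\Pi^2_1$ by Lemma \ref{lem:Basic}(i), and all of its sections are non-empty by Lemma \ref{lem:Basic}(v). Suppose that $N$ contains a uniformization or a representation of $R$, and pick an adequate $r$ such that this object is in $\OD_r$. In both cases, the section of $R$ at $r$ has an element in $\OD_r$, a contradiction.

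(ii) Pick an adequate $r$ such that $A\subseteq\VL$ and its complement have representations in $\OD_r$. Set $E=(\VL\cap\OD_r)\setminus A$. By Lemma \ref{lem:Basic}(v), this set is coded by an element of $\VL$. If $S\in\OD_r$ represents a set that is not contained in $A$, then Proposition \ref{prop:Leftmost} shows that $A_S\cap E\neq\emptyset$. Therefore, we have $x\in A$ if and only if there is a representation $S\in\OD_r$ with $x\in A_S$ and $A_S\cap E=\emptyset$. Ill-foundedness of trees on ordinals is a $\Delta_1$-property in $\mathrm{ZF}$, so this is a $\mathbf{\Sigma}^2_1$-definition of $A$. The same argument applies to the complement.
\end{proof}

\section{Trees on ordinals}\label{section:Trees}

The aim of this section is the following result. Its content lies in the map $h$: since ${}^\omega B$ is well-orderable in $N$, it is trivial to find a tree on ordinals that merely has the right projection.

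\begin{thm}\label{thm:Trees}
Let $B\in V_\lambda$ and let $T\in N_\Theta$ be a tree on $B\times Z$ for some set $Z$. Then $N_\Theta$ contains a tree $S$ on $B\times\eta$, for some ordinal $\eta$, and a map $h:T\to S$ such that the following statements hold:
\begin{enumerate}
\item $p[S]=p[T]$.
\item The map $h$ preserves the extension relation and does not change first coordinates.
\end{enumerate}
\end{thm}

We call a set \emph{small} if its cardinality is less than $\lambda$. Given $\beta<\Theta$, let $\DD_\beta$ be the family of all small subsets of $\beta$ in $\OD_\lhd$. Since $V_\lambda\subseteq\OD_\lhd$, this family is closed under subsets and finite unions, and every function from an element of $V_\lambda$ to an element of $\DD_\beta$ is in $\OD_\lhd$. By Lemma \ref{lem:Basic}, we have $\DD_\beta\in N_\Theta$, and the canonical well-ordering of $\OD_\lhd$ induces a bijection $\iota_\beta\in\OD_\lhd$ from $\DD_\beta$ to an ordinal below $\Theta$.

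We will show that countable unions of such sets have large order types, even if the sets must be taken from a given elementary submodel. Fix a sufficiently large regular cardinal $\chi$.

\begin{defn}
An elementary submodel $H$ of $H_\chi$ is \emph{suitable} if $V_\lambda\subseteq H$ and $H$ is the union of countably many small elements of $H$.
\end{defn}

Every element of $H_\chi$ belongs to a suitable model: take the union of an $\in$-chain of length $\omega$ of elementary submodels of cardinality $\lambda$ that contain the given set and include $V_\lambda$. If $H$ is suitable and $a\in H$ is small, then $H$ contains a bijection between $a$ and an ordinal below $\lambda$, and hence
\begin{equation}\label{eq:Small}
a\cup\PP(a)\subseteq H.
\end{equation}
It follows that every family $\XX\subseteq\DD_\beta\cap H$ can be written as $\bigcup_{m<\omega}\XX_m$, where $\XX_m\in H$ and both $\XX_m$ and $\bigcup\XX_m$ are small. We call the sets $\XX_m$ in such a decomposition \emph{pieces} of $\XX$.

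Set $\kappa=\lambda_0$. This cardinal is Woodin and $\mu$-supercompact for all $\mu<\lambda$ (see \cite{Dim18} and \cite{Kan03}). Let $\QQ=\QQ_{<\kappa}$ be Woodin's countable stationary tower. We need the following facts from \cite[Section 2.7]{Lar04}. If $G$ is $\QQ$-generic over $V$, then the generic ultrapower is well-founded, and it yields an elementary embedding $i:V\to M$ into a transitive class. The elements of $M$ have the form $[f]$ for functions $f\in V$ whose domain is in $G$, and \L o\'s's Theorem holds. For every $\mu<\kappa$, the set $i[\mu]$ is a countable set in $M$.

If $\beta<\Theta$, then all functions from conditions in $\QQ$ to $\beta$ are in $N$, and the ordinal $[f]$ is the rank of $f$ in the ordering that $G$ induces on these functions. Therefore, the relation ``$q\Vdash[f]=\check\alpha$'' for such functions is computed correctly in $N$ and in $H_\chi$. The same is true for ultrapowers of $\beta$ by countably complete ultrafilters $U\in V_\lambda$. Define
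\begin{align*}
\beta'&=\sup\Set{\alpha+1}{\exists q\in\QQ\ \exists f:q\to\beta\ \ q\Vdash[f]=\check\alpha},\\
\beta^*&=\sup\Set{j_U(\beta')}{\text{$U\in V_\lambda$ is a countably complete ultrafilter}}.
\end{align*}
Lemma \ref{lem:Basic} gives $\beta\leq\beta'\leq\beta^*<\Theta$, and the map $\beta\mapsto\beta^*$ is in $N$.

The next lemma is the combinatorial core of the paper. Its proof twice uses an ordinal as a name for a function modulo a filter, a device familiar from Shelah's choiceless pcf theory \cite{She97}.

\begin{lem}\label{lem:Countable}
Let $H$ be suitable, let $\beta<\Theta$ and let $\XX\subseteq\DD_\beta\cap H$ be small. Then there is a countable family $\XX^*\subseteq\DD_{\beta^*}\cap H$ with $\otp(\bigcup\XX^*)\geq\otp(\bigcup\XX)$.
\end{lem}

\begin{proof}
Set $\gamma=\otp(\bigcup\XX)$ and decompose $\XX$ into pieces $\XX_m$. Call a pair $\langle q,F\rangle$ \emph{decided} if $q\in\QQ$, $F:q\to\XX_m$ for some $m$, and $q$ decides the value of the ordinal $[\iota_\beta\circ F]$. For such a pair, define
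\[
Y(q,F)=\Set{\alpha\in\Ord}{\exists q'\leq q\ \ q'\Vdash\check\alpha\in[F]}.
\]
Let $\YY$ be the family of all these sets. Since $\QQ$ and $\XX$ are small and $\lambda$ is a strong limit cardinal, the family $\YY$ is small.

\begin{claim*}
$\YY\subseteq\DD_{\beta'}\cap H$.
\end{claim*}

\begin{proof}[Proof of the Claim]
Let $\langle q,F\rangle$ be decided with $F:q\to\XX_m$. Every element of $Y(q,F)$ is the value that some $q'\in\QQ$ forces for $[f]$, for some $f:q'\to\bigcup\XX_m$. Hence $Y(q,F)$ is a small subset of $\beta'$. By \eqref{eq:Small}, we have $F\in H$ and therefore $Y(q,F)\in H$.

Let $\xi$ be the value that $q$ forces for $[\iota_\beta\circ F]$. If $F':q\to\DD_\beta$ is any function with $q\Vdash[\iota_\beta\circ F']=\check\xi$, then $q\Vdash[F']=[F]$, and so $F'$ yields the same set as $F$. This defines $Y(q,F)$ in $N$ from $q$, $\kappa$, $\xi$ and $\iota_\beta$, which are all in $\OD_\lhd$.
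\end{proof}

\begin{claim*}
For all $\mu<\kappa$ and $c:\YY\to\mu$, there is a countable $\sigma\subseteq\mu$ with $\otp(\bigcup c^{-1}[\sigma])\geq\gamma$.
\end{claim*}

\begin{proof}[Proof of the Claim]
Let $i:V\to M$ be given by a $\QQ$-generic filter $G$. If $\alpha\in i(\bigcup\XX)$, then there are $m<\omega$, $q\in G$ and $F:q\to\XX_m$ with $\alpha\in[F]$. After strengthening $q$ within $G$ and lifting $F$ to the new condition, we may assume that $\langle q,F\rangle$ is decided. Then $\alpha\in Y(q,F)$. Thus $i(\bigcup\XX)\subseteq\bigcup\YY$, and hence $\otp(\bigcup\YY)\geq i(\gamma)$.

The set $\sigma=i[\mu]$ is a countable subset of $i(\mu)$ in $M$. For every $Y\in\YY$, we have $i(c)(i(Y))\in\sigma$. Hence $\bigcup i(c)^{-1}[\sigma]$ includes $i[\bigcup\YY]$ and has order type at least $i(\gamma)$. The claim follows by elementarity.
\end{proof}

Now, pick a cardinal $\mu<\lambda$ with $\mu\geq\kappa$ and $\mu\geq 2^{2^{|\YY|}}$. Let $e:V\to M'$ be the ultrapower by a normal fine ultrafilter $U$ on $\PP_\kappa(\mu)$. Call two elements of $e(\YY)$ equivalent if they belong to the same members of $e[\PP(\YY)]$. Since $M'$ is closed under $\mu$-sequences, this equivalence relation is in $M'$ and has at most $\mu<e(\kappa)$ classes there. Applying the last claim in $M'$, we find countably many classes $\CC$ such that the union of the sets $\bigcup\CC$ has order type at least $e(\gamma)\geq\gamma$. The following claim therefore completes the proof.

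\begin{claim*}
If $\CC$ is an equivalence class, then $\bigcup\CC\in\DD_{\beta^*}\cap H$.
\end{claim*}

\begin{proof}[Proof of the Claim]
The sets $\ZZ\subseteq\YY$ with $\CC\subseteq e(\ZZ)$ form a countably complete ultrafilter on $\YY$, and $\CC$ is the intersection of their images under $e$. This ultrafilter contains a piece $\YY_m$ of $\YY$. Pick $\rho<\lambda$ and a bijection $F:\rho\to\YY_m$ in $H$, and let $W\in V_\lambda$ be the corresponding ultrafilter on $\rho$. Then
\[
\textstyle\bigcup\CC=\bigcup\Set{e(F)(\alpha)}{\alpha\in\bigcap_{a\in W}e(a)}.
\]
This set is contained in $e(\bigcup\YY_m)$, so it is a small subset of $\beta^*$. It is definable from $U$, $W$ and $F$, both in $H_\chi$ and in $N$. In particular, it is an element of $H$. The right-hand side is unchanged if $F$ is replaced by a function $F':\rho\to\DD_{\beta'}$ that agrees with $F$ on a set in $W$. Hence $\bigcup\CC$ is definable in $N$ from $U$, $W$, $\iota_{\beta'}$ and the ordinal $[\iota_{\beta'}\circ F]_W$. All of these are in $\OD_\lhd$.
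\end{proof}

We let $\XX^*$ consist of the sets $\bigcup\CC$ for the countably many classes found above.
\end{proof}

Working in $N$, define an increasing function $\Lambda:\Theta\to\Theta$ by $\Lambda(0)=0$, $\Lambda(\zeta+1)=\Lambda(\zeta)+1$ and $\Lambda(\zeta)=(\sup_{\xi<\zeta}\Lambda(\xi))^*$ for limit ordinals $\zeta$. Its values stay below $\Theta$ by Lemma \ref{lem:Basic}(iii).

\begin{lem}\label{lem:Copy}
If $H$ is suitable with $\Lambda\in H$ and $\zeta\in H\cap\Theta$, then there is a countable family $\XX\subseteq\DD_{\Lambda(\zeta)}\cap H$ with $\otp(\bigcup\XX)\geq\otp(H\cap\zeta)$.
\end{lem}

\begin{proof}
We argue by induction on $\zeta\in H\cap\Theta$. The case $\zeta=0$ is trivial. If $\zeta=\xi+1$, then $\xi\in H$, and we add the set $\{\Lambda(\xi)\}$ to the family for $\xi$.

Let $\zeta$ be a limit ordinal. The set $H\cap\zeta$ has no maximum and has cardinality at most $\lambda$. Since $\lambda$ is singular, it has a small cofinal subset $I$. The union of the families for the ordinals in $I$ is a small subfamily $\XX$ of $\DD_\beta\cap H$, where $\beta=\sup_{\xi<\zeta}\Lambda(\xi)$. It satisfies
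\[
\textstyle\otp(\bigcup\XX)\geq\sup_{\xi\in I}\otp(H\cap\xi)=\otp(H\cap\zeta).
\]
Lemma \ref{lem:Countable}, which does not require $\XX$ to be an element of $H$, now gives the desired family.
\end{proof}

We turn these order embeddings, which depend on $H$, into a single map in $N$ by means of a closed game. The game has a canonical winning strategy because the moves of the closed player are well-ordered. Games are used in a similar way in \cite{BK84}.

\begin{proof}[Proof of Theorem \ref{thm:Trees}]
We may assume that $T\neq\emptyset$. Set $Q={}^\omega B\setminus p[T]$, an element of $V_\lambda$. For $b\in Q$, the tree $T_b=\Set{t}{\langle b\rest|t|,t\rangle\in T}$ is well-founded. Let $\rho_b$ be its rank function. The sequence of these functions is in $N$, and Lemma \ref{lem:Basic} yields $\zeta<\Theta$ above all of their values. For $u=\langle s,t\rangle\in T$, define
\[
I_s=\Set{\langle b,m\rangle}{b\in Q,\ m\leq|s|,\ b\rest m=s\rest m}
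\]
and let $R_u:I_s\to\zeta$ be given by $R_u(b,m)=\rho_b(t\rest m)$. If $u'$ extends $u$, then $R_{u'}$ extends $R_u$. We use the notation $I_s$ for all $s\in{}^{<\omega}B$.

Let $S$ consist of all pairs $\langle s,\seq{\langle g_n,f_n\rangle}{n<|s|}\rangle$ with $s\in{}^{<\omega}B$ such that the following statements hold for all $n<|s|$:
\begin{itemize}
\item $g_n$ is a function from $I_{s\rest(n+1)}$ to $\omega$.
\item $f_n$ is a function with domain $\Set{d\in I_{s\rest(n+1)}}{g_n(d)\leq n}$ and $\ran(f_n)\in\DD_{\Lambda(\zeta)}$.
\item If $m<n$, then $g_m\subseteq g_n$ and $f_m\subseteq f_n$.
\item $f_n(b,m+1)<f_n(b,m)$ whenever both sides are defined.
\end{itemize}
Thus $g_n(d)$ announces a stage by which $d$ will receive an ordinal. The pairs $\langle g_n,f_n\rangle$ that occur here are in $\OD_\lhd$, and they form a set in $N_\Theta$. We may therefore regard $S$ as a tree on $B\times\eta$ in $N_\Theta$.

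We have $p[S]\cap Q=\emptyset$. Indeed, along a branch with first coordinate $b\in Q$, the function $f=\bigcup_n f_n$ would be defined at every pair $\langle b,m\rangle$, and the ordinals $f(b,m)$ would be strictly decreasing in $m$.

Consider the following game. In round $n$, Player I plays a node $u_n=\langle s_n,t_n\rangle\in T$ of length $n+1$ that extends the earlier moves of Player I. Player II answers with a pair $\langle g_n,f_n\rangle$ such that $\langle s_n,\seq{\langle g_m,f_m\rangle}{m\leq n}\rangle\in S$. A player who cannot move loses, and Player II wins all infinite plays. The set of positions of this game is an element of $N$.

\begin{claim*}
Player I has no winning strategy in $V$.
\end{claim*}

\begin{proof}[Proof of the Claim]
Given a strategy $\tau$ for Player I, pick a suitable $H$ that contains $\tau$, $T$, $\zeta$ and $\Lambda$. Lemma \ref{lem:Copy} yields an increasing sequence $\seq{X_m}{m<\omega}$ of elements of $\DD_{\Lambda(\zeta)}\cap H$ and an order-preserving map $o:H\cap\zeta\to\bigcup_m X_m$.

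We describe a play against $\tau$ in which every position belongs to $H$. If the current position is in $H$, then so is the next move $u_n=\langle s_n,t_n\rangle$ of $\tau$, and \eqref{eq:Small} gives $\ran(R_{u_n})\subseteq H\cap\zeta$. For $d\in I_{s_n}$, let $g_n(d)$ be the least $m$ with $o(R_{u_n}(d))\in X_m$. Let $f_n$ be the restriction of $o\circ R_{u_n}$ to the set of all $d$ with $g_n(d)\leq n$. Then $\ran(f_n)\subseteq X_n$, and $\langle g_n,f_n\rangle$ is a legal move. Since $g_n\in V_\lambda$ and $f_n\subseteq I_{s_n}\times X_n$, this move is in $H$ by \eqref{eq:Small}. Hence Player II can always move, and $\tau$ is not winning.
\end{proof}

Let $\mathcal{L}$ be the least set of positions with Player I to move that contains every position in which Player I has a move all of whose legal answers lead into $\mathcal{L}$. This inductive definition is absolute between $N$ and $V$. If the empty position were in $\mathcal{L}$, then the Axiom of Choice would provide a winning strategy for Player I in $V$. By the claim, it is not in $\mathcal{L}$. Therefore, Player II wins by always playing the least answer that leads to a position outside $\mathcal{L}$. This strategy is in $N$.

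For $u\in T$, let $h(u)$ be the node of $S$ that this strategy produces when Player I plays the non-empty initial segments of $u$. Then $h\in N_\Theta$ satisfies (ii). It follows that $p[T]\subseteq p[S]$, and we have already seen the converse inclusion.
\end{proof}

\section{$\Sigma^2_1$-definability at I0-cardinals}\label{section:Suslin}

In this section, we prove the following statement and derive Theorem \ref{thm:Suslin} from it:

\begin{thm}\label{thm:Relation}
For every $\Sigma^2_1$-set $A\subseteq\VL$, there is a well-founded Suslin relation $\sqsubset$ on $\VL$ such that $x\sqsubset z$ holds for all $x\in A$ and $z\in\VL\setminus A$.
\end{thm}

Given a limit ordinal $\alpha<\Theta$, call an elementary embedding $k:N_\alpha\to N_\alpha$ \emph{canonical} if $\crit(k)<\lambda=k(\lambda)$ and $k(\pi_\alpha(x))=\pi_\alpha(k(x))$ for all $x\in\VL$. Since $k(x)=\bigcup_{\beta<\lambda}k(x\cap V_\beta)$ for $x\in\VL$, such an embedding is uniformly definable in $N$ from $\alpha$ and $k\rest V_\lambda$. Hence the canonical embeddings of $N_\alpha$ form an element of $N_\Theta$, and every $\omega$-sequence of them is in $N$. If $j(\alpha)=\alpha$, then $j\rest N_\alpha$ is canonical. By Kunen's theorem \cite{Kun71}, a canonical embedding $k$ has no fixed points in the interval $[\crit(k),\lambda)$.

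Let $\delta>0$ be least with $N_\delta\prec_{\Sigma_1}N$. Closing off under witnesses with Lemma \ref{lem:Basic}(ii) and (iii) shows that $\delta<\Theta$. This is a limit ordinal, the set $N_\delta$ is closed under the rank function, and $j(\delta)=\delta$.

\begin{defn}
\begin{enumerate}
\item $\EE_0$ is the set of all canonical embeddings of $N_\delta$.
\item $\EE_{n+1}$ is the set of all $k\in\EE_n$ such that, for all $a,b\in N_\delta$ and $\alpha<\crit(k)$, there is $\ell\in\EE_n$ with $\ell(a)=k(a)$, $b\in\ran(\ell)$ and $\alpha<\crit(\ell)<\crit(k)$.
\item A \emph{chain} is a sequence $\seq{k_n}{n<\omega}$ with $k_n\in\EE_n$ whose critical points $\nu_n$ are strictly increasing with supremum $\nu<\lambda$.
\item A \emph{thread} through this chain is a sequence $\seq{x_n}{n<\omega}$ in $\VL$ with $k_n(x_{n+1})=x_n$ for all $n$. Its \emph{limit} is the set of all $a\in V_\nu$ with $a\in x_n$ for all large $n$.
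\end{enumerate}
\end{defn}

In (iv), the set $x_m\cap V_{\nu_n}$ is the same for all $m\geq n$. So the limit is equal to $\bigcup_n(x_{n+1}\cap V_{\nu_n})$. Each $\EE_n$ is definable in $N$ from $\lambda$ and is therefore fixed by $j$. The next proposition is the square root argument of Martin and Laver (see \cite{Lav97} and \cite{Lav01}).

\begin{prop}\label{prop:Roots}
$j\rest N_\delta\in\EE_n$ for all $n<\omega$.
\end{prop}

\begin{proof}
Assume that $j\rest N_\delta\in\EE_n$, and fix $a,b\in N_\delta$ and $\alpha<\lambda_0$. Then $j\rest N_\delta$ witnesses that there is $\ell\in j(\EE_n)$ with $\ell(j(a))=j(j(a))$, $j(b)\in\ran(\ell)$ and $j(\alpha)<\crit(\ell)<j(\lambda_0)$. By elementarity, there is $\ell\in\EE_n$ with $\ell(a)=j(a)$, $b\in\ran(\ell)$ and $\alpha<\crit(\ell)<\lambda_0$.
\end{proof}

The following lemma is a form of the \emph{inverse limit reflection} developed in \cite{Lav97}, \cite{Lav01} and \cite{Cra15}, and the method of replacing a tail of a chain by square roots comes from these papers. We need the conclusion for every chain, and we give a direct proof.

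\begin{lem}\label{lem:Reflection}
Let $\seq{k_n}{n<\omega}$ be a chain whose critical points have supremum $\nu$, and let $\seq{x_n}{n<\omega}$ and $\seq{z_n}{n<\omega}$ be threads through it with limits $\bar x$ and $\bar z$. Then there is an ordinal $\bar\delta>0$ with
\[
\langle L_{\bar\delta}(V_{\nu+1}),\in,V_{\nu+1},\bar x,\bar z\rangle\equiv\langle N_\delta,\in,\VL,x_0,z_0\rangle.
\]
\end{lem}

\begin{proof}
Set $\nu_n=\crit(k_n)$ and $\nu_{-1}=0$. Given $s<\omega$, call a finite set $F\subseteq{}^\omega N_\delta$ \emph{$s$-coherent} if there are embeddings $\ell_n\in\EE_{n-s}$, for $n\geq s$, such that $\nu_{n-1}<\crit(\ell_n)\leq\nu_n$ and $\ell_n(a_{n+1})=a_n$ for all $\vec a\in F$. In this case, a formula evaluated in $N_\delta$ at the $n$-th terms of members of $F$ has the same truth value for all $n\geq s$. If this value is true, then we say that the formula \emph{holds eventually}. Note that $s$-coherent sets are $(s+1)$-coherent.

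\begin{claim*}
If $F$ is $s$-coherent and a formula $\exists v\,\psi(v)$ with parameters in $F$ holds eventually, then there is $\vec b$ such that $F\cup\{\vec b\}$ is $(s+1)$-coherent and $\psi(\vec b)$ holds eventually.
\end{claim*}

\begin{proof}[Proof of the Claim]
Let the embeddings $\ell_n$ witness that $F$ is $s$-coherent. Set $b_n=\emptyset$ for $n\leq s$ and let $b_{s+1}$ witness the formula at index $s+1$. Suppose that $n>s$ and $b_n$ is defined. Since $\ell_n\in\EE_{n-s}$, there is $\ell'_n\in\EE_{n-s-1}$ that agrees with $\ell_n$ on the finite set $\Set{a_{n+1}}{\vec a\in F}$, has $b_n$ in its range and satisfies $\nu_{n-1}<\crit(\ell'_n)<\crit(\ell_n)$. Let $b_{n+1}$ be the preimage of $b_n$ under $\ell'_n$. The embeddings $\ell'_n$ witness the claim.
\end{proof}

\begin{claim*}
If $F$ is $s$-coherent and $\bar y\subseteq V_\nu$, then there is a sequence $\vec y$ in $\VL$ such that $F\cup\{\vec y\}$ is $s$-coherent and $y_n\cap V_{\nu_{n-1}}=\bar y\cap V_{\nu_{n-1}}$ for all $n\geq s$. If $\bar y\in V_\nu$, then we can also ensure that $y_n=\bar y$ for all large $n$.
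\end{claim*}

\begin{proof}[Proof of the Claim]
With $\ell_n$ as before, set $y_n=\emptyset$ for $n<s$, and for $n\geq s$ define
\[
y_n=\bigcup_{m\geq n}(\ell_n\circ\cdots\circ\ell_m)(\bar y\cap V_{\nu_m}).
\]
The union is increasing, because $\ell_{m+1}$ fixes $\bar y\cap V_{\nu_m}$. Since $\ell_n$ commutes with countable unions of elements of $V_\lambda$, we get $\ell_n(y_{n+1})=y_n$. The other assertions hold because $\crit(\ell_m)>\nu_{n-1}$ for all $m\geq n$.
\end{proof}

Let $F_0$ consist of the two given threads and the constant sequences with values $V_\lambda$ and $\VL$. This set is $0$-coherent. Pass to a generic extension in which the ground model set $V_{\nu+1}$ is countable. All notation continues to refer to the ground model. By bookkeeping, we find an increasing sequence $\seq{F_s}{s<\omega}$ such that each $F_s$ is an $s$-coherent set in $V$, the first claim is applied to every existential formula with parameters in $F=\bigcup_s F_s$ that holds eventually, and the second claim is applied to every $\bar y\in V_{\nu+1}$.

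Let $M$ be the quotient of $F$ by eventual equality, with the relation of eventual membership. By induction on formulas, a formula is true in $M$ if and only if it holds eventually. For $\vec a\in F_s$, the ranks of the sets $a_n$ with $n\geq s$ are non-increasing, and hence eventually constant. These eventual ranks show that $M$ is well-founded. We identify $M$ with its transitive collapse.

Suppose that $\vec a\in F_s$ has eventual rank $\rho<\lambda$, and let the embeddings $\ell_n$ witness that $F_s$ is $s$-coherent. For large $n$, we have $\ell_n(\rho)=\rho$, and hence $\rho<\crit(\ell_n)<\nu$. Thus $\vec a$ is eventually constant with a value in $V_\nu$. Conversely, the second claim ensures that every element of $V_\nu$ occurs as such a value. By $\in$-induction, each of these sequences collapses to its eventual value, and the constant sequence with value $V_\lambda$ collapses to $V_\nu$.

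It follows that a sequence $\vec y\in F$ whose terms are eventually in $\VL$ collapses to the set of all $a\in V_\nu$ with $a\in y_n$ for large $n$. This set is in $V$, because $\vec y\in V$. By the second claim, every element of $V_{\nu+1}$ arises in this way. So the constant sequence with value $\VL$ collapses to $V_{\nu+1}$, and the two given threads collapse to $\bar x$ and $\bar z$. By condensation, we have $M=L_{\bar\delta}(V_{\nu+1})$ for some $\bar\delta>0$. Since $F_0$ is $0$-coherent, the stated elementary equivalence holds, and it is absolute to $V$.
\end{proof}

We also need the usual argument for the well-foundedness of the $\omega$-th iterate (compare \cite{Mar80} and \cite{Woo11}). We write $j^n$ for the $n$-fold composition of $j$.

\begin{lem}\label{lem:Iteration}
Let $\theta<\Theta$ be a limit ordinal with $j(\theta)=\theta$, and set $i_n=j^n(j\rest N_\theta)$ for $n<\omega$.
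\begin{enumerate}
\item Each $i_n$ is a canonical embedding of $N_\theta$ with critical point $\lambda_n$, the sequence $\seq{i_n}{n<\omega}$ is in $N$, and $i_n(j^n(a))=j^{n+1}(a)$ for all $a\in N_\theta$.
\item There is no sequence $\seq{\alpha_n}{n<\omega}$ of ordinals in $N_\theta$ with $\alpha_{n+1}<i_n(\alpha_n)$ for all $n$.
\end{enumerate}
\end{lem}

\begin{proof}
The first two assertions of (i) follow from elementarity and our remarks on canonical embeddings. For the third, apply $j^n$ to the equation $i_0(a)=j(a)$.

For (ii), call $\alpha$ \emph{$m$-bad} if there is a sequence of ordinals in $N_\theta$ with $\alpha_0=\alpha$ and $\alpha_{n+1}<i_{m+n}(\alpha_n)$ for all $n$. All such sequences are in $N$. Suppose that $\alpha$ is the least $0$-bad ordinal. Since $j$ sends $\seq{i_n}{n<\omega}$ to $\seq{i_{n+1}}{n<\omega}$, the least $1$-bad ordinal is $j(\alpha)=i_0(\alpha)$. But the term $\alpha_1$ of a witness for $\alpha$ is a smaller $1$-bad ordinal.
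\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Relation}]
Let $A=\Set{x\in\VL}{N\models\varphi(x,\VL)}$ for a $\Sigma_1$-formula $\varphi$. We may assume that $\emptyset\neq A\neq\VL$. For each inaccessible $\mu<\lambda$, we define a tree $T_\mu$ on $V_\mu\times V_\mu\times(\EE_0\times\VL^2)$. A node of length $n$ is given by embeddings $k_0,\ldots,k_{n-1}$ and elements $x_0,\ldots,x_n,z_0,\ldots,z_n$ of $\VL$ with the following properties:
\begin{itemize}
\item $k_m\in\EE_m$ for $m<n$, and the ordinals $\nu_m=\crit(k_m)$ are strictly increasing and below $\mu$.
\item $x_0\in A$ and $z_0\notin A$.
\item $k_m(x_{m+1})=x_m$ and $k_m(z_{m+1})=z_m$ for $m<n$.
\end{itemize}
For $m<n$, the $m$-th terms of the three coordinates of this node are
\[
\langle\nu_m,x_{m+1}\cap V_{\nu_m}\rangle,\qquad\langle\nu_m,z_{m+1}\cap V_{\nu_m}\rangle,\qquad\langle k_m,x_{m+1},z_{m+1}\rangle.
\]
Set $T=T_{\lambda_0}$, an element of $N_\Theta$. The map $\mu\mapsto T_\mu$ is definable in $N$ from $\lambda$, so $j^n(T)=T_{\lambda_n}$.

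\begin{claim*}
There is no sequence $\seq{b_m}{m<\omega}$ with $\langle b_{m+1},b_m\rangle\in p[T]$ for all $m$.
\end{claim*}

\begin{proof}[Proof of the Claim]
Given a sequence $b=\seq{\langle\nu_n,a_n\rangle}{n<\omega}$ with $a_n\subseteq V_{\nu_n}$ and $\nu=\sup_n\nu_n$, let $\|b\|$ be the least $\alpha>0$ with $L_\alpha(V_{\nu+1})\models\varphi(\bigcup_n a_n,V_{\nu+1})$. Set $\|b\|=\infty$ if there is no such $\alpha$.

A branch witnessing $\langle b,c\rangle\in p[T]$ consists of a chain and two threads with $x_0\in A$ and $z_0\notin A$. The limits $\bar x$ and $\bar z$ of these threads are the unions used in the definitions of $\|b\|$ and $\|c\|$. By the choice of $\delta$ and Lemma \ref{lem:Reflection}, some $L_{\bar\delta}(V_{\nu+1})$ satisfies $\varphi(\bar x,V_{\nu+1})\wedge\neg\varphi(\bar z,V_{\nu+1})$. As $\varphi$ is a $\Sigma_1$-formula, this gives $\|b\|\leq\bar\delta<\|c\|$, and the claim follows.
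\end{proof}

Apply Theorem \ref{thm:Trees} to $T$ with $B=V_{\lambda_0}\times V_{\lambda_0}$. We obtain a tree $S$ on $V_{\lambda_0}\times V_{\lambda_0}\times\eta$ and a map $h:T\to S$. As in the proof of the Kunen--Martin theorem, let $K$ be the set of all tuples $\langle s_0,\ldots,s_n,t_0,\ldots,t_{n-1}\rangle$, for $n<\omega$, that consist of sequences of length $n$ and satisfy $\langle s_{m+1},s_m,t_m\rangle\in S$ for all $m<n$. A tuple $\langle s'_0,\ldots,s'_{n+1},t'_0,\ldots,t'_n\rangle$ in $K$ is a \emph{successor} of this tuple if $s_m\subseteq s'_m$ for $m\leq n$ and $t_m\subseteq t'_m$ for $m<n$. Since $p[S]=p[T]$, the claim shows that there is no infinite sequence of successors. So $N_\Theta$ contains a function $\rho:K\to\Ord$ that strictly decreases from each tuple to its successors.

We can choose these objects below a fixed point of $j$. For each inaccessible $\mu<\lambda$, take the least $\alpha<\Theta$, if there is one, such that $N_\alpha$ contains $T_\mu$ and objects $S$, $h$, $K$ and $\rho$ related to $T_\mu$ as above. Let $\theta$ be the least limit ordinal above $\delta$ and all these ordinals. Then $\theta<\Theta$ by Lemma \ref{lem:Basic}(iii), and $j(\theta)=\theta$ because $\theta$ is definable in $N$ from $\lambda$. From now on, assume that $T,S,h,K,\rho\in N_\theta$, and let the embeddings $i_n$ be as in Lemma \ref{lem:Iteration}.

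For $x\in\VL$, set $x^\circ=\seq{\langle\lambda_n,x\cap V_{\lambda_n}\rangle}{n<\omega}$. Note that $x^\circ\rest n\in V_{\lambda_n}$ is fixed by $i_n$. Define $x\sqsubset z$ to hold if there is a sequence $\seq{t_n}{n<\omega}$ with
\begin{equation}\label{eq:Relation}
\langle x^\circ\rest n,\ z^\circ\rest n,\ t_n\rangle\in j^n(S)\quad\text{and}\quad i_n(t_n)\subseteq t_{n+1}
\end{equation}
for all $n<\omega$. By Lemma \ref{lem:Iteration}(i), the sequences $\seq{i_n}{n<\omega}$ and $\seq{j^n(S)}{n<\omega}$ are in $N$. Each $t_n$ is a finite sequence of ordinals in $N_\theta$ and can be coded by one ordinal. The finite approximations to \eqref{eq:Relation} therefore form a representation of $\sqsubset$ in $N$.

\begin{claim*}
If $x\in A$ and $z\in\VL\setminus A$, then $x\sqsubset z$.
\end{claim*}

\begin{proof}[Proof of the Claim]
Let $u_0$ be the empty node. Given $u_n$, obtain $u_{n+1}$ by appending the terms $x^\circ(n)$, $z^\circ(n)$ and $\langle i_n\rest N_\delta,x,z\rangle$ to the three coordinates of $i_n(u_n)$. We show by induction that $u_n$ is a node of $j^n(T)=T_{\lambda_n}$ whose first two coordinates are $x^\circ\rest n$ and $z^\circ\rest n$.

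Assume this for $n$. Then $i_n(u_n)$ is a node of $j^{n+1}(T)$ with the same first two coordinates, so its embeddings have critical points $\lambda_0,\ldots,\lambda_{n-1}$. The new embedding $i_n\rest N_\delta=j^n(j\rest N_\delta)$ has critical point $\lambda_n<\lambda_{n+1}$, and it is in $\EE_n$ by Proposition \ref{prop:Roots}. If $n=0$, then it sends $x$ and $z$ to $j(x)\in A$ and $j(z)\notin A$. If $n>0$, then the last pair of sets recorded in $u_n$ is $\langle x,z\rangle$. Hence the last pair recorded in $i_n(u_n)$ is $\langle i_n(x),i_n(z)\rangle$, which is the image of $\langle x,z\rangle$ under the new embedding. In both cases, $u_{n+1}\in T_{\lambda_{n+1}}$.

Let $t_n$ be the last coordinate of $j^n(h)(u_n)\in j^n(S)$. The node
\[
i_n(j^n(h)(u_n))=j^{n+1}(h)(i_n(u_n))
\]
is an initial segment of $j^{n+1}(h)(u_{n+1})$. Therefore \eqref{eq:Relation} holds.
\end{proof}

\begin{claim*}
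The relation $\sqsubset$ is well-founded.
\end{claim*}

\begin{proof}[Proof of the Claim]
Suppose that $\seq{t^m_n}{n<\omega}$ witnesses $x_{m+1}\sqsubset x_m$ for each $m<\omega$. Set
\[
v_n=\langle x_0^\circ\rest n,\ldots,x_n^\circ\rest n,\ t^0_n,\ldots,t^{n-1}_n\rangle\in j^n(K)
\]
and $\alpha_n=j^n(\rho)(v_n)$. By \eqref{eq:Relation}, the tuple $v_{n+1}$ is a successor of $i_n(v_n)$ in $j^{n+1}(K)$. Hence
\[
\alpha_{n+1}<j^{n+1}(\rho)(i_n(v_n))=i_n(\alpha_n)
\]
for all $n$, contradicting Lemma \ref{lem:Iteration}(ii).
\end{proof}

The last two claims show that $\sqsubset$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Suslin}]
Sections of Suslin sets are Suslin, and tuples can be coded. So it suffices to consider a $\Sigma^2_1$-set $A\subsetneq\VL$. Let $\sqsubset$ be given by Theorem \ref{thm:Relation}, and pick a $\sqsubset$-minimal element $z$ of $\VL\setminus A$. Every element of $A$ is below $z$, and no other element of $\VL$ is. Thus $A=\Set{x}{x\sqsubset z}$ is Suslin.
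\end{proof}

\section{The Scale Property}\label{section:Scales}

The trees constructed above are defined from a large fragment of $j$. To obtain scales of the right complexity, we use, for each point, the first ordinal definable tree that verifies its membership in the given set.

\begin{proof}[Proof of Theorem \ref{thm:Scales}]
There are only countably many $\Sigma^2_1$-relations. By Theorem \ref{thm:Suslin}, there is an adequate $w$ such that each of them has a representation in $\OD_w$. Let $r$ code a pair with first component $w$. Then $r$ is adequate, and every $\Sigma^2_1(r)$-relation has a representation in $\OD_r$ by Proposition \ref{prop:Leftmost}.

Let $A\subseteq\VL^m$ be defined by the $\Sigma_1$-formula $\varphi(\vec x,r,\VL)$. Call an ordinal $\gamma$ \emph{valid} if it is the G\"odel code of a pair $\langle\xi,\alpha\rangle$ with $\alpha>0$ such that $S_\gamma=D^r_\xi$ is a representation of a set $A_\gamma\subseteq\VL^m$, and $N_\alpha\models\varphi(\vec x,r,\VL)$ for all $\vec x\in A_\gamma$. Then $A_\gamma\subseteq A$ for all valid $\gamma$. Taking $\alpha=\delta$, we see that $A_\gamma=A$ for some valid $\gamma$.

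For trees on a well-ordered set, both ill-foundedness and the property of being the leftmost branch are $\Delta_1$ in $\mathrm{ZF}$, with the well-ordering as a parameter. Hence the statements ``$\gamma$ is valid'' and ``$\gamma$ is valid and $\vec x\in A_\gamma$'' are $\Delta_1$ over $N$ in the parameters $r$ and $\VL$.

(i) Assume that $m=1$. For $x\in A$, let $\gamma_x$ be the least valid $\gamma$ with $x\in A_\gamma$, and let $b_x$ be the leftmost sequence such that $\langle\hat x,b_x\rangle$ is a branch through $S_{\gamma_x}$. Let $\varphi_n(x)$ be the rank of $\langle\gamma_x,b_x(0),\ldots,b_x(n)\rangle$ in the lexicographic ordering of the tuples of this length that arise from elements of $A$.

Suppose that elements $x_i$ of $A$ converge to $x$ and that each sequence $\seq{\varphi_n(x_i)}{i<\omega}$ is eventually constant. Then the ordinals $\gamma_{x_i}$ have an eventual value $\gamma$, and the sequences $b_{x_i}$ converge pointwise to some $b$. The pair $\langle\hat x,b\rangle$ is a branch through $S_\gamma$. Hence $x\in A$ and $\gamma_x\leq\gamma$, and if $\gamma_x=\gamma$, then $b_x$ is lexicographically at most $b$. So the maps $\varphi_n$ form a scale.

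We have $x\in A$ and $\varphi_n(x)\leq\varphi_n(y)$ if and only if there is a valid $\gamma$ with the following properties:
\begin{itemize}
\item $x\in A_\gamma$, and neither $x$ nor $y$ is in $A_{\gamma'}$ for a valid $\gamma'<\gamma$.
\item If $y\in A_\gamma$, then the first $n+1$ terms of the leftmost branch of $S_\gamma$ over $\hat x$ are lexicographically at most those of the leftmost branch over $\hat y$.
\end{itemize}
This is a $\Sigma^2_1(r)$-condition. Replacing ``at most'' by ``less than'' defines the strict relation.

(ii) Assume that $m=2$. Given $x$ in the domain of $A$, let $\gamma$ be the least valid ordinal such that $x$ is in the domain of $A_\gamma$. Fixing the first coordinate $\hat x$ in $S_\gamma$ gives an ill-founded tree on a set $V_\lambda\times\eta$, which we well-order using $\lhd$. Its leftmost branch has the form $\langle\hat y,b\rangle$ with $\langle x,y\rangle\in A$. The function $x\mapsto y$ uniformizes $A$, and the above description of its graph is $\Sigma^2_1(r)$.
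\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Basis}]
Statement (i) combines Theorems \ref{thm:Suslin} and \ref{thm:Negative}(ii). For (ii), pick $r$ with $B\in\OD_r$. Let $\xi$ be least such that $D^r_\xi\subseteq\VL$ and $\langle\VL,\in,D^r_\xi\rangle\models\psi(x)$. This condition on $\xi$ is $\Delta_1$ over $N$ in $x$, $r$ and $\VL$. Hence $D^r_\xi$ is $\mathbf{\Delta}^2_1$, and (i) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Correct}]
Let $A$ be the set of all $\langle n,x,y\rangle$ such that $n$ is the G\"odel number of a formula $\psi$ with $\langle\VL,\in\rangle\models\psi(x,y)$. This set is $\Sigma^2_1$, so it has a representation $S\in N$. Let $M$ be an inner model as in the statement. Suppose that $x\in\VL\cap M$ and $\VL\models\exists y\,\psi(x,y)$. The tree obtained from $S$ by fixing the coordinates for $\psi$ and $x$ is in $M$. It is ill-founded in $V$, and therefore in $M$. A branch in $M$ yields $y\in M$ with $\VL\models\psi(x,y)$. Since finitely many parameters can be coded by one, the Tarski--Vaught test gives $\VL\cap M\prec\VL$.
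\end{proof}

\section{Open questions}

Two parts of the classical picture remain out of reach of our arguments. The uniformizing functions that we obtain for $\Sigma^1_n$-relations are only shown to be $\mathbf{\Sigma}^2_1$. For sets of reals, the periodicity theorems give much sharper bounds.

\begin{question}
Assume that there is an I0-embedding at $\lambda$. Does the class of sets that are $\Pi^1_{2n+1}$-definable over $V_\lambda$ with parameters in $\VL$ have the scale property for every $n<\omega$? Does a non-trivial elementary embedding from $\VL$ to itself suffice for this?
\end{question}

In $L(\mathbb{R})$, Wadge's Lemma turns the failure of $\Pi^2_1$-uniformization into the statement that all Suslin sets are $\mathbf{\Sigma}^2_1$. Our proof of Theorem \ref{thm:Negative}(ii) avoids this lemma, but it needs a tree for the complement.

\begin{question}
Assume that there is an I0-embedding at $\lambda$. Is every Suslin subset of $\VL$ a $\mathbf{\Sigma}^2_1$-set?
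\end{question}

\begin{thebibliography}{BDM25}

\bibitem[BDM25]{BDM25} F. Barrera, V. Dimonte and S. M\"uller, \emph{The $\lambda$-PSP at $\lambda$-$\Pi^1_1$ sets}, arXiv:2504.15675.

\bibitem[BK84]{BK84} H. S. Becker and A. S. Kechris, \emph{Sets of ordinals constructible from trees and the third Victoria Delfino problem}, in: Axiomatic Set Theory, Contemp. Math. 31, Amer. Math. Soc., 1984, 13--29.

\bibitem[Cra15]{Cra15} S. S. Cramer, \emph{Inverse limit reflection and the structure of $L(V_{\lambda+1})$}, J. Math. Log. 15 (2015), 1550001.

\bibitem[Dim18]{Dim18} V. Dimonte, \emph{I0 and rank-into-rank axioms}, Boll. Unione Mat. Ital. 11 (2018), 315--361.

\bibitem[DIL23]{DIL23} V. Dimonte, M. Iannella and P. L\"ucke, \emph{Descriptive properties of I2-embeddings}, arXiv:2311.00376.

\bibitem[DMR25]{DMR25} V. Dimonte and L. Motto Ros, \emph{Generalized descriptive set theory at singular cardinals of countable cofinality}, arXiv:2511.16188.

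\bibitem[DPT24]{DPT24} V. Dimonte, A. Poveda and S. Thei, \emph{The Baire and perfect set properties at singulars cardinals}, arXiv:2408.05973.

\bibitem[Kan03]{Kan03} A. Kanamori, \emph{The Higher Infinite}, second edition, Springer, 2003.

\bibitem[Kun71]{Kun71} K. Kunen, \emph{Elementary embeddings and infinitary combinatorics}, J. Symbolic Logic 36 (1971), 407--413.

\bibitem[Lar04]{Lar04} P. B. Larson, \emph{The Stationary Tower: Notes on a Course by W. Hugh Woodin}, University Lecture Series 32, Amer. Math. Soc., 2004.

\bibitem[Lav97]{Lav97} R. Laver, \emph{Implications between strong large cardinal axioms}, Ann. Pure Appl. Logic 90 (1997), 79--90.

\bibitem[Lav01]{Lav01} R. Laver, \emph{Reflection of elementary embedding axioms on the $L[V_{\lambda+1}]$ hierarchy}, Ann. Pure Appl. Logic 107 (2001), 227--238.

\bibitem[Mar80]{Mar80} D. A. Martin, \emph{Infinite games}, in: Proceedings of the International Congress of Mathematicians (Helsinki, 1978), Acad. Sci. Fennica, 1980, 269--273.

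\bibitem[MS83]{MS83} D. A. Martin and J. R. Steel, \emph{The extent of scales in $L(\mathbb{R})$}, in: Cabal Seminar 79--81, Lecture Notes in Math. 1019, Springer, 1983, 86--96.

\bibitem[She97]{She97} S. Shelah, \emph{Set theory without choice: not everything on cofinality is possible}, Arch. Math. Logic 36 (1997), 81--125.

\bibitem[Woo11]{Woo11} W. H. Woodin, \emph{Suitable extender models II: beyond $\omega$-huge}, J. Math. Log. 11 (2011), 115--436.

\end{thebibliography}

\end{document}
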